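\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\let \e=\varepsilon
\let \si=\sigma
\let \ga=\gamma
\let \ka=\kappa

\begin{document}
\title[The $A_2$ exponent of the bi-parameter commutator]
{On the sharp $A_2$ exponent for bi-parameter commutators with product $BMO$ symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^2(w)$ norm of the commutator of the Hilbert transform with a $BMO$ function can grow quadratically in the $A_2$ constant of $w$, and no faster. We find the corresponding exponent for $[H_1,[H_2,b]]$, where $b$ belongs to the Chang-Fefferman product $BMO$. It equals $9/4$. The upper bound holds up to a logarithmic factor, and the lower bound holds without one. The proof uses a partition theorem which limits how deeply $w$ and $w^{-1}$ can concentrate at one point in two different directions.
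\end{abstract}

\maketitle

\section{Introduction}
\subsection{A weighted bound for the bi-parameter commutator}
In one parameter, the dependence of the weighted norms of singular integrals on the weight is known precisely. The norm of the Hilbert transform $H$ on $L^2(w)$ is at most a multiple of $[w]_{A_2}$, by a theorem of S. Petermichl \cite{P2}. For commutators, D. Chung, C. Pereyra and C. P\'erez \cite{CPP} proved the sharp estimate
\begin{equation}\label{cpp}
\|[H,b]\|_{L^2(w)}\le C[w]_{A_2}^2\|b\|_{BMO}.
\end{equation}
Their proof conjugates $H$ by $e^{zb}$, following \cite{CRW}. A. Lerner, S. Ombrosi and I. Rivera-R\'{\i}os \cite{LOR} later derived (\ref{cpp}), and a two-weight extension of it, from a pointwise domination of the commutator by sparse operators.

Our subject is the counterpart of (\ref{cpp}) in two parameters. For a weight $w$ on $\R^2$, put $\si=w^{-1}$ and
$$[w]_{A_2}=\sup_R\av{w}_R\av{\si}_R,$$
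where $\av{\cdot}_R$ is the average and $R$ runs over the rectangles with sides parallel to the axes. Let $H_1,H_2$ be the Hilbert transforms in the two variables. The product Hardy space $H^1$ is normed by the sum of the $L^1$ norms of $h,H_1h,H_2h$ and $H_1H_2h$. From now on $BMO$ means its dual, which was described by S.-Y. A. Chang and R. Fefferman \cite{CF}. We study
$$C_b=[H_1,[H_2,b]].$$
Let $P_\e$, $\e\in\{-1,1\}^2$, be the Fourier projections onto the quadrants. For bounded $b$ and $f,g\in L^2$,
\begin{equation}\label{form}
\int (C_bf)g=-4\sum_\e\e_1\e_2\langle b,P_\e f\cdot P_\e g\rangle.
\end{equation}
Each product on the right is in $H^1$, and its $H^1$ and $L^1$ norms are comparable. Thus (\ref{form}) defines $C_b$ for every $b\in BMO$ (see \cite{FS}).

Unweighted bounds for such commutators of general Calder\'on-Zygmund operators are due to L. Dalenc and Y. Ou \cite{DO}. Weighted bounds were obtained by I. Holmes, S. Petermichl and B. Wick \cite{HPW} and by K. Li, H. Martikainen and E. Vuorinen \cite{LMV}, without the optimal dependence on the weight. Tensor products show that the exponent of $[w]_{A_2}$ for $C_b$ is at least $2$. Applying the one-parameter theorem four times in (\ref{form}) shows that it is at most $4$. We know of no published improvement of either bound. For the simpler strong maximal operator, A. Lerner \cite{L} recently disproved the linear bound, and S. Ombrosi and G. Rey \cite{OR} lowered the exponent given by iteration from $2$ to $7/4$.

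We prove the following estimate.

\begin{theorem}\label{upper}
There is an absolute constant $C$ such that for all $b\in BMO$ and $w\in A_2$,
$$\|C_b\|_{L^2(w)}\le C[w]_{A_2}^{9/4}\log^C({\rm e}+[w]_{A_2})\|b\|_{BMO}.$$
\end{theorem}

Neither proof of (\ref{cpp}) carries over to this setting. Product $BMO$ contains $b=\log|x|\log|y|$, for which $e^{tb}$ is not locally integrable for any $t>0$, so conjugation is impossible. Sparse domination in its usual form fails in two parameters \cite{BCOR,Hu}.

\subsection{Optimality of the exponent}
Our second result shows that the power in Theorem \ref{upper} cannot be lowered. In particular, (\ref{cpp}) does not extend to two parameters.

\begin{theorem}\label{lower}
There is $c>0$ with the following property. For every $A\ge 1$ there exist $w$ and $b$ such that $[w]_{A_2}\le A$, $\|b\|_{BMO}\le 1$ and
$$\|C_b\|_{L^2(w)}\ge cA^{9/4}.$$
\end{theorem}

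We do not decide whether a logarithm is needed in Theorem \ref{upper}. Nor do we treat $p\ne2$, or singular integrals other than $H_1$ and $H_2$.

\subsection{A partition theorem for $A_2$ weights}
Along the way we need the growth of $\|H_1H_2\|_{L^2(w)}$, whose exponent is $5/4$ (Lemma \ref{shifted} and Proposition \ref{double}). Inserted in (\ref{form}), this gives only $5/2$. The remaining gain comes from the fact that the two factors in (\ref{form}) cannot be extremal at the same points. Roughly, one is large where $w$ concentrates through many scales, and the other where $\si$ does. In the plane both things can happen at one point, in different directions, as for $w=|x|^{1-1/n_1}|y|^{-1+1/n_2}$. Here the numbers of scales satisfy $n_1n_2\approx[w]_{A_2}$. The next theorem says that no weight can do essentially better.

Let $Q_0=I_0\times J_0$, and halve $I_0$ and $J_0$ repeatedly, finitely many times. The intervals so obtained, and their products, are called dyadic. A product of two minimal intervals is a \emph{cell}. A dyadic rectangle $I\times J$ is a \emph{segment in direction} 1 if $J$ is minimal, and a \emph{segment in direction} 2 if $I$ is minimal. Let $w$ be constant on cells, and suppose that
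\begin{equation}\label{a2}
\av{w}_R\av{\si}_R\le A=2^L\quad\text{for all dyadic }R,
\end{equation}
where $L$ is an integer larger than a suitable absolute constant. We call a union of cells $Z$ \emph{$(\si,i,n)$-light} if
$$\si\big(\{z\in S\cap Z:\si(z)>2^n\av{\si}_S\}\big)\le A^{-4}\si(S)$$
for every segment $S$ in direction $i$. The definition for $w$ is the same.

\begin{theorem}\label{part}
Assume (\ref{a2}). For every $k=0,\dots,L$ there is a partition $Q_0=Z_1\cup Z_2$ such that $Z_1$ is $(\si,1,2^kL^3)$-light and $Z_2$ is $(w,2,2^{-k}AL^3)$-light.
\end{theorem}

The reverse H\"older inequality alone gives a depth of about $A$ in each direction. In Theorem \ref{part} it is the product of the two depths that is about $A$.

\vskip 3mm
Section 2 fixes notation and proves some one-dimensional estimates. Theorem \ref{part} is established in Section 3 and applied to Theorem \ref{upper} in Section 4. The example for Theorem \ref{lower} is built in Section 5.

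\section{Preliminaries}
\subsection{Dyadic rectangles and Carleson sequences}
Up to Section 4.4 we work on $Q_0$ under (\ref{a2}). All intervals and rectangles are dyadic, all sets are unions of cells, and all functions are real and constant on cells. We write $X\lesssim Y$ for $X\le CY$ and $X\lessapprox Y$ for $X\le CL^CY$, with $C$ absolute, and we put $\|f\|_v=\|f\|_{L^2(v)}$. Every statement remains true if $w$ and $\si$, or the two directions, are interchanged.

For an interval $I$ with halves $I_\pm$, let
$$r_I=1_{I_+}-1_{I_-},\qquad \Delta_If=\tfrac12(\av{f}_{I_+}-\av{f}_{I_-}).$$
For a minimal interval it is convenient to set $\Delta_If=\av{f}_I$ and $I_\pm=I$. If $R=I\times J$, then $\Delta_R=\Delta_I\Delta_J$. We call $R$ \emph{proper} if neither side is minimal, and then put $r_R=r_I\otimes r_J$. A \emph{Haar sum} is a function $F=\sum\Delta_RF\,r_R$, the sum being over proper $R$. For such $F$ define
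\begin{align*}
(SF)^2&=\sum_{R\ \rm proper}(\Delta_RF)^21_R,\\
X_2F(x,y)^2&=\sum_{I\ni x,\ I\ \rm not\ minimal}\ \max_{J\ni y}\av{\Delta_IF}_J^2,
\end{align*}
and define $X_1F$ symmetrically.

The one-dimensional maximal operator has norm $\lesssim A$ on $L^2(w)$ \cite{Bu}. So the dyadic strong maximal operator $M$ has norm $\lesssim A^2$ on $L^2(w)$ and on $L^2(\si)$. By Jensen's inequality,
\begin{equation}\label{jensen}
\av{w}_R\av{\sqrt\si}_R^2\ge1,\qquad\text{and hence}\quad \av{\si}_R\le A\av{\sqrt\si}_R^2.
\end{equation}

The \emph{Carleson constant} of a sequence $\ga_R\ge0$ is the least $K$ such that $\sum_{R\subset\Omega}\ga_R|R|\le K|\Omega|$ for all sets $\Omega$. We use three standard facts:
\begin{gather}
\sum_R\ga_Rc_R^2|R|\le K\int\max_Rc_R^21_R,\label{c1}\\
\int\Big(\sum_R\ga_R^{1/2}|c_R|1_R\Big)^2\lesssim K\sum_Rc_R^2|R|,\label{c2}\\
\sum_R\ga_R^{1/2}|c_R||R|\lesssim K^{1/2}\int\Big(\sum_Rc_R^21_R\Big)^{1/2}.\label{c3}
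\end{gather}
The first follows by integrating over level sets. The second follows from the first by duality and the $L^2$ bound for $M$. The third is the discrete $H^1$-$BMO$ inequality (see \cite{CF,HPW}).

\subsection{Estimates on a line}
Let $v>0$ be a function of one variable and let $a\ge1$. An interval $I$ is \emph{$a$-flat} if $\av{v}_I\le a\av{\sqrt v}_I^2$. Doob's inequality gives, for every $I$,
\begin{equation}\label{flat}
\int_I\max\{\av{v}_{I'}1_{I'}:I'\subset I,\ I'\text{ is $a$-flat}\}\le4a\,v(I).
\end{equation}
Let $D_k(I)$ be the set of $x$ for which there are $a$-flat intervals $I\supset I^1\supset\dots\supset I^k\ni x$ with $\av{v}_{I^{i+1}}\ge2\av{v}_{I^i}$ for all $i$. Put $D_0(I)=I$.

\begin{lemma}\label{chain}
We have $v(D_k(I))\le2e^{-ck/a}v(I)$ with an absolute $c>0$.
\end{lemma}

\begin{proof}
Let $\Omega_j$ be the union of the $a$-flat subintervals of $I$ with average in $(2^j,2^{j+1}]$. Then $v(\Omega_j)\le2^{j+1}|\Omega_j|$, so $\sum_jv(\Omega_j)\le16a\,v(I)$ by (\ref{flat}). A point of $D_k(I)$ belongs to $k$ of these sets. Hence $v(D_{k_0}(I))\le v(I)/2$ for $k_0=\lceil32a\rceil$. The set $D_{k_0}(I)$ is the disjoint union of the maximal intervals $I'$ that end a chain of length $k_0$, and $D_{k_0+k}(I)\subset\bigcup D_k(I')$. The lemma follows by induction.
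\end{proof}

By (\ref{jensen}), all intervals are $A$-flat for the restriction of $\si$ to a line. Averages at most double on passing to a half, so a point of a segment $S$ with $\si>2^n\av{\si}_S$ has a chain of length at least $n/2$. Consequently
\begin{equation}\label{rh}
\si\big(\{z\in S:\si(z)>2^{AL^2}\av{\si}_S\}\big)\le A^{-5}\si(S).
\end{equation}

Now let $v\ge0$, and let $\mathcal J$ be a family of intervals on which $v$ has positive averages. Denote by $\ka(\mathcal J,v)$ the least $\ka\ge1$ such that
$$\int_{Q}\max\{\av{v}_J1_J:J\in\mathcal J,\ J\subset Q\}\le\ka\,v(Q)\qquad(Q\in\mathcal J).$$
The next lemma is a local form of the lower square function estimates in \cite{CWW,PPo}. We write $F^*=\max_J|\av{F}_J|1_J$.

\begin{lemma}\label{one}
If $F=\sum_{J\in\mathcal J}c_Jr_J$, then $\|F^*\|_v^2\lesssim\ka(\mathcal J,v)\sum_Jc_J^2v(J)$.
\end{lemma}

\begin{proof}
Put $\ka=\ka(\mathcal J,v)$. We build a family $\mathcal Q$, starting with the maximal members of $\mathcal J$. The successors of $Q\in\mathcal Q$ are the maximal $J\in\mathcal J$, $J\subset Q$, with $\av{v}_J/\av{v}_Q\notin(1/4,4)$. Outside $(1/4,4)$ we have $\sqrt t\le\frac25(1+t)$. So the sum of $\av{v}^{1/2}_{Q'}|Q'|$ over the successors of $Q$ is at most $\frac45\av{v}_Q^{1/2}|Q|$, and
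$$\sum_{Q'\in\mathcal Q,\,Q'\subset Q}\av{v}_{Q'}^{1/2}|Q'|\le5\av{v}_Q^{1/2}|Q|.$$
Hence any members of $\mathcal Q$ with averages in $(2^j,2^{j+1}]$ have total length at most a constant times the measure of their union. Summing over $j$, we get
\begin{equation}\label{pack}
\sum_{Q'\in\mathcal Q,\,Q'\subset Q}v(Q')\lesssim\ka\,v(Q)\qquad(Q\in\mathcal Q).
\end{equation}

Assign each $J\in\mathcal J$ to the smallest $Q\in\mathcal Q$ containing it, and split $F=\sum F_Q$ accordingly. The set $\{F_Q^*>t\}$ is a disjoint union of halves of intervals assigned to $Q$, and on these halves the average of $v$ is at most $8\av{v}_Q$. By Doob's inequality,
$$B^2:=\sum_Q\|F_Q^*\|_v^2\lesssim\sum_Q\av{v}_Q\int F_Q^2\lesssim\sum_Jc_J^2v(J).$$
Let $\Phi=\sum_QF_Q^*\ge F^*$. The function $F_Q^*$ is constant on each member of $\mathcal Q$ strictly inside $Q$. Expanding the square and using (\ref{pack}), we find
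$$\|\Phi\|_v^2\le B^2+2\sum_Q\min_Q\Phi\int F_Q^*v\lesssim B^2+\ka^{1/2}\|\Phi\|_vB,$$
which proves the lemma.
\end{proof}

\subsection{Light sets}
In a single direction, $w$ and $\si$ can be separated almost completely.

\begin{lemma}\label{dich}
For $i=1,2$, the rectangle $Q_0$ is the disjoint union of a $(\si,i,6L)$-light set and a $(w,i,6L)$-light set.
\end{lemma}

\begin{proof}
Let $S(z)$ be the smallest segment $S\ni z$ in direction $i$, if there is one, such that $\av{\si}_S>A^6\si(z)$ or $\av{w}_S>A^6w(z)$. Put $z$ in the first set if $S(z)$ satisfies the first inequality or does not exist, and in the second set otherwise.

Let $z\in S$ belong to the first set, with $\si(z)>A^6\av{\si}_S$. Then $\av{w}_S>A^6w(z)$, so $S(z)$ exists and lies in $S$. Therefore $\si(z)<A^{-6}\av{\si}_{S(z)}$. By (\ref{flat}), such points have $\si$-measure at most $4A^{-5}\si(S)$. The second set is treated in the same way.
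\end{proof}

\begin{lemma}\label{onlight}
Let $Z$ be $(\si,2,n)$-light, $n\ge L$. For every Haar sum $F$,
$$\|1_ZX_2F\|_\si^2\lesssim n\|SF\|_\si^2,\qquad \|1_ZF\|_\si^2\lesssim n\|X_1F\|_\si^2.$$
\end{lemma}

\begin{proof}
Fix a vertical line and put $\nu=\si1_Z$ on it. We show that
$$\|\phi^*\|_\nu^2\lesssim n\sum c_J^2\si(J)\quad\text{for}\quad\phi=\sum c_Jr_J.$$
The two assertions then follow by taking $\phi=\Delta_IF$ and $\phi=F(x,\cdot)$. We split $\phi$ according to whether $\nu(J)\ge\si(J)/A$ or not.

Let $J$ be of the first kind, and let $D$ be the part of $J\cap Z$ where $\si>2^n\av{\si}_J$. On $J\setminus D$ we have $\nu\le2^nA\av{\nu}_J$, so the weak type $(1,1)$ inequality gives $\int_J(\nu1_{J\setminus D})^*\lesssim n\nu(J)$. Also
$$\int_J(\si1_D)^*\le\|(\si1_D)^*\|_w\,\si(J)^{1/2}\lesssim A\si(D)^{1/2}\si(J)^{1/2}\le\nu(J).$$
So Lemma \ref{one} applies with $v=\nu$ and $\ka\lesssim n$.

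For intervals of the second kind use $v=\nu+\si/A$. On them $v(J)\approx\si(J)/A$, and $\ka\lesssim A$ by (\ref{flat}). Lemma \ref{one} again gives the required bound.
\end{proof}

\section{Proof of Theorem \ref{part}}
Put $a_1=2^k$, $a_2=2^{-k}A$ and $n_i=a_iL^3$. The partition will be obtained by duality from an estimate for intersections.

\begin{lemma}\label{hall}
Let $E=\{1/2<\si\le1\}$. Let $\mathcal H$ be a family of segments in direction $1$ with $\av{\si}_S\le2^{1-n_1}$, and let $\mathcal V$ be a family of segments in direction $2$ with $\av{w}_S\le2^{1-n_2}$. If $H$ and $V$ are their unions, then
$$|E\cap H\cap V|\le A^{-6}\big(\si(H)+w(V)\big).$$
\end{lemma}

\begin{proof}
Write $E'=E\cap H\cap V$ and $\mu=\si(H)+w(V)$. We may assume that each family is disjoint. Let $z=(x,y)\in E'$ and $1\le s<n_1$. Within the segment of $\mathcal H$ through $z$, let $I_s=I_s(z)$ be the largest interval containing $x$ on which $\si(\cdot,y)$ has average greater than $2^{-s}$. This average is at most $2^{1-s}$, and $I_s$ increases with $s$. For fixed $s$, the sets $I_s(z)\times\{y\}$ are equal or disjoint, and their union $H_s$ has measure at most $2^s\mu$.

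Define $J_t=J_t(z)$ and $V_t$, $1\le t<n_2$, in the same way from $w$ and $\mathcal V$. Then $|V_t|\le2^t\mu$. We study the grid of rectangles
$$Q_{s,t}=Q_{s,t}(z)=I_s\times J_t.$$
Let $D_m(I;y')$ be the set of Lemma \ref{chain} for $v=\si(\cdot,y')$ and $a=128a_1$.

\vskip 2mm
\emph{Step 1.} Fix $s,t$, an integer $m\ge0$ and $\alpha,\beta>0$. Let $B$ be the set of $z=(x,y)\in E'$ such that
$$\av{\si}_{Q_{s,t}}\le\alpha2^{t-s},\qquad\av{w}_{Q_{s,t}}\le\beta2^{s-t},$$
and $x\in D_m(I_s;y')$ for at least $1/16$ of the points $y'\in J_t$. We claim that
\begin{equation}\label{four}
|B|\lesssim\big(\alpha e^{-cm/a_1}\big)^{2/3}\beta^{1/3}\mu.
\end{equation}

Let $U$ consist of the points $u=(x,y')\in V_t$ with $\si(u)\ge2^t/200$ for which some interval $I$ satisfies
$$x\in D_m(I;y'),\qquad\av{\si(\cdot,y')}_I\le100\alpha2^{t-s}.$$
Let $I(u)$ be the smallest such interval. Let $W$ consist of the points $u'=(x',y)\in H_s$ with $w(u')\ge2^s/200$ for which some $J\ni y$ satisfies $\av{w(x',\cdot)}_J\le100\beta2^{s-t}$. Let $J(u')$ be the smallest such $J$. Split $U=\bigcup U_l$ by the length $l$ of the interval $J_t$ through the point, and split $W=\bigcup W_h$ by the length $h$ of the interval $I_s$.

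Let $z\in B$. By Chebyshev's inequality, for at least $1/25$ of the points $y'\in J_t$ we have $(x,y')\in U$ and $I(x,y')\subset I_s$. Similarly, for at least half of the points $x'\in I_s$ we have $(x',y)\in W$ and $J(x',y)\subset J_t$. Grouping the points $z$ by their rectangle $Q_{s,t}$, we obtain
$$|B|\lesssim\sum_{Q=I\times J}\frac{|\{u\in U_{|J|}\cap Q:I(u)\subset I\}|\,|\{u'\in W_{|I|}\cap Q:J(u')\subset J\}|}{|Q|}.$$
Spread the mass of each point $u\in U_l$ uniformly over $I(u)$ on its own horizontal line, and call the resulting function $f_l$. Obtain $g_h$ from $W_h$ by vertical spreading over $J(u')$. The two factors in the numerator are at most $\int_Qf_{|J|}$ and $\int_Qg_{|I|}$. Let $\mathbb E^i_l$ denote averaging over the intervals of length $l$ in direction $i$. The dual form of Doob's inequality gives
$$|B|\lesssim\sum_{h,l}\int\mathbb E^2_lf_l\cdot\mathbb E^1_hg_h\lesssim\Big\|\sum_lf_l\Big\|_{L^3}\Big\|\sum_hg_h\Big\|_{L^{3/2}}.$$

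On a horizontal line, let $I$ be one of the intervals $I(u)$. All points $u$ of that line with $I(u)\subset I$ lie in $D_m(I;y')$ and have $\si(u)\gtrsim2^t$. By Lemma \ref{chain}, their measure is $\lesssim\delta_1|I|$, where $\delta_1=\alpha e^{-cm/a_1}2^{-s}$. The one-dimensional Carleson embedding theorem, in its dual form, yields $\int(\sum f_l)^3\lesssim\delta_1^2|V_t|$. Likewise $\int(\sum g_h)^{3/2}\lesssim\delta_2^{1/2}|H_s|$ with $\delta_2=\beta2^{-t}$. The powers of $2^s$ and $2^t$ cancel, and (\ref{four}) follows.

\vskip 2mm
\emph{Step 2.} If $2^{-j-1}<2^{s-t}\av{\si}_{Q_{s,t}}\le2^{-j}$, then (\ref{a2}) allows us to use (\ref{four}) with $m=0$, $\alpha=2^{-j}$ and $\beta=A2^{j+1}$. So such points have measure $\lesssim A^{1/3}2^{-j/3}\mu$. Sum over $j\ge30L$ and over the at most $A^2$ pairs $(s,t)$, and argue symmetrically for $w$. Using (\ref{a2}) once more, we see that outside a subset of $E'$ of measure $\lesssim A^{-7}\mu$,
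\begin{equation}\label{grid}
2^{s-t}\av{\si}_{Q_{s,t}},\ 2^{t-s}\av{w}_{Q_{s,t}}\in[A^{-30},A^{31}]\quad\text{for all }s,t.
\end{equation}

\vskip 2mm
\emph{Step 3.} Let $z$ satisfy (\ref{grid}), and keep only those $s$ and $t$ that are multiples of $70L$. Let $m_Q$ be a median of $\si$ on $Q$. Since $a_1a_2=A$, each $Q=Q_{s,t}$ satisfies
$$\av{\si}_Q\le a_1m_Q\qquad\text{or}\qquad\av{w}_Q\le a_2/m_Q.$$
So either the first inequality holds for some $t$ and at least half of the values $s$, or the second holds for some $s$ and at least half of the values $t$. By symmetry it is enough to consider the first case, with $t$ fixed.

Let $Q=I_s\times J_t$ satisfy the first inequality. For at least $1/4$ of the points $y'\in J_t$, we have $\si(\cdot,y')\ge m_Q$ on a quarter of $I_s$. For at least $7/8$ of them, $\av{\si(\cdot,y')}_{I_s}\le8\av{\si}_Q$. Hence, for at least $1/8$ of them, $I_s$ is $128a_1$-flat for $\si(\cdot,y')$ and
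$$2^{s-t}\av{\si(\cdot,y')}_{I_s}\in[A^{-32},A^{32}].$$
There are $\gtrsim a_1L^2$ such values of $s$. By averaging, for at least $1/16$ of the points $y'$ both properties hold for $1/16$ of these values. As the values are $70L$ apart, the corresponding intervals form a chain. Thus $x\in D_m(I_{n_1-1};y')$ for a fixed $m\approx a_1L^2$.

Apply (\ref{four}) with $s=n_1-1$ and $\alpha=\beta=A^{31}$, and sum over $t$. The points satisfying (\ref{grid}) have measure $\lesssim A^{33}e^{-cL^2}\mu$. Since $L$ is large, the lemma follows from this and Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{part}]
We first find $\rho:E\to[0,1]$ such that
\begin{equation}\label{rho}
\int_{E\cap S}\rho\le A^{-6}\si(S),\qquad\int_{E\cap S'}(1-\rho)\le A^{-6}w(S')
\end{equation}
for all segments $S$ in direction 1 with $\av{\si}_S\le2^{1-n_1}$ and all segments $S'$ in direction 2 with $\av{w}_{S'}\le2^{1-n_2}$.

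Suppose there is no such $\rho$. Separation of convex sets then gives combinations $\Phi$ of the $1_S$ and $\Psi$ of the $1_{S'}$, with non-negative coefficients, such that
$$\int_E\min(\Phi,\Psi)>A^{-6}\Big(\int\Phi\si+\int\Psi w\Big).$$
But $\{\Phi>\lambda\}$ and $\{\Psi>\lambda\}$ are unions of segments $S$ and $S'$ respectively. Applying Lemma \ref{hall} to them and integrating in $\lambda$, we get the opposite inequality. So $\rho$ exists.

Put the points of $E$ with $\rho\ge1/2$ in $Z_1$ and the others in $Z_2$. Do the same on each set $E_j=\{2^{j-1}<\si\le2^j\}$, using $2^{-j}\si$ and $2^jw$ in place of $\si$ and $w$.

Let $S$ be a segment in direction 1. If $E_j$ contains a point with $\si>2^{n_1}\av{\si}_S$, then (\ref{rho}) gives $\si(Z_1\cap E_j\cap S)\le2A^{-6}\si(S)$. We use this for the lowest $AL^2+1$ such values of $j$, and (\ref{rh}) for the rest. This shows that $Z_1$ is $(\si,1,n_1)$-light. The argument for $Z_2$ is the same.
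\end{proof}

\section{Proof of Theorem \ref{upper}}
\subsection{Two Carleson sequences}
Let $\e=1/L$, so that $A^\e=2$. Our first lemma is a discrete weighted variant of an inequality of K. Merryfield \cite{M}. Its sums run over all rectangles, proper or not, and $R'$ ranges over the products $I_\pm\times J_\pm$ when $R=I\times J$.

\begin{lemma}\label{merry}
For all functions $f,g$ and $v>0$,
$$\sum_R(\Delta_Rf)^2\av{v}_R^{\e-1}\av{g}_R^2|R|\lesssim L^4\sum_R\max_{R'}\big(\av{f}_{R'}^2\av{v}_{R'}^{\e-1}\big)(\Delta_Rg)^2|R|.$$
In particular, taking $g=1$,
\begin{equation}\label{nocut}
\sum_R(\Delta_Rf)^2\av{v}_R^{\e-1}|R|\lesssim L^4\int f^2v^{\e-1}.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove the one-dimensional version with constant $L^2$. Indeed, we can apply that version in $y$ to $(\Delta_If,\av{v}_I,\av{g}_I)$, and then in $x$ to $(\av{f}_{J_\pm},\av{v}_{J_\pm},\Delta_Jg)$.

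Put $\theta=1-\e$ and $B_I=\av{f}_I^2\av{v}_I^{-\theta}$. Fix a non-minimal $I$ and let $\alpha=\Delta_If$. For $|t|\le1$ set
$$f_t=\av{f}_I+t\alpha,\quad v_t=\av{v}_I+t\Delta_Iv,\quad s=f_t\Delta_Iv/v_t,\quad\varphi(t)=f_t^2v_t^{-\theta}.$$
Then $\varphi'=v_t^{-\theta}f_t(2\alpha-\theta s)$ and
$$\varphi''=v_t^{-\theta}\big(2\alpha^2-4\theta\alpha s+\theta(1+\theta)s^2\big)\gtrsim\e v_t^{-\theta}(\alpha^2+s^2).$$
Hence $(\varphi')^2\lesssim L\varphi\varphi''$, and
$$\delta_I:=\frac{B_{I_+}+B_{I_-}}2-B_I=\frac12\int_{-1}^1(1-|t|)\varphi''(t)dt\gtrsim\e\alpha^2\av{v}_I^{-\theta}.$$
Choose $|t_0|\le1/2$ with $\varphi''(t_0)\le4\delta_I$. Taylor's formula at $t_0$ gives $|B_{I_+}-B_{I_-}|\lesssim|\varphi'(t_0)|+\delta_I$. Both $\varphi(t_0)$ and $\delta_I$ are at most $\max B_{I_\pm}$, so $(B_{I_+}-B_{I_-})^2\lesssim L\delta_I\max B_{I_\pm}$. Therefore
\begin{align*}
\frac12\sum_\pm B_{I_\pm}\av{g}_{I_\pm}^2-B_I\av{g}_I^2&\ge\delta_I\av{g}_I^2+(B_{I_+}-B_{I_-})\av{g}_I\Delta_Ig\\
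&\ge\frac12\delta_I\av{g}_I^2-CL\max B_{I_\pm}(\Delta_Ig)^2.
\end{align*}
Multiply by $|I|$ and sum over the non-minimal $I$. The left side telescopes to at most the sum of $B_I\av{g}_I^2|I|$ over the minimal intervals. By our convention, this last sum is exactly the contribution of the minimal intervals to each side of the desired inequality.
\end{proof}

\begin{lemma}\label{carl}
Let $|g|\le\sqrt\si$. For $R$ in some family of rectangles, let $m_R$ be a number such that each of the sets $\{\si\le m_R\}$ and $\{\si\ge m_R\}$ fills at least $1/32$ of $R$. Then the sequences
$$\frac{(\Delta_Rg)^2}{\av{\si}_R}\qquad\text{and}\qquad\frac{(\Delta_R\si)^2}{A\,m_R\av{\si}_R}$$
have Carleson constants $\lessapprox1$.
\end{lemma}

\begin{proof}
Suppose that $m/2<m_R\le m$, where $m$ is a power of $2$. Then $m\lesssim\av{\si}_R\lesssim Am$ and $\av{w}_R\lesssim A/m$. So the set $\{A^{-2}\le\si/m\le A^2\}$ fills half of $R$. These sets overlap $O(L)$ times as $m$ varies. By the $L^2$ bound for $M$, it is therefore enough to treat a single $m$.

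Let $\Omega$ be a union of such rectangles, and put $E=\Omega\cap\{\si\le m\}$. Since $M1_E\ge1/32$ on $\Omega$, we have $\si(\Omega)\lesssim A^4m|\Omega|$. By H\"older's inequality, $\int_\Omega\si^\e\lesssim m^\e|\Omega|$. The first assertion now follows from (\ref{nocut}) with $f=g1_\Omega$ and $v=\si$.

For the second, let $f=\si1_\Omega$ and $G=E\cap\{Mf\le A^5m\}$. Then
$$|E\setminus G|\le m\,w\{Mf>A^5m\}\lesssim A^{-6}m^{-1}\si(\Omega)\lesssim A^{-2}|\Omega|.$$
If a rectangle $R$ meets $G$, then $\av{f}_R\le Am\min(A^4,\av{1_G}_R^{-1})$ by (\ref{a2}). Hence
$$\av{f}_{R'}^2\av{\si}_{R'}^{\e-1}\le(4\av{f}_R)^{1+\e}\lesssim Am^{1+\e}\av{1_G}_R^{\e-1}.$$
Apply Lemma \ref{merry} with $v=\si$ and the cutoff $1_G$. Then apply (\ref{nocut}) to $1_G$ with $v=1_G+\delta$, and let $\delta\to0$. We get
$$\sum_{R\subset\Omega}(\Delta_R\si)^2\av{\si}_R^{\e-1}\av{1_G}_R^2|R|\lesssim L^8Am^{1+\e}|\Omega|.$$
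This controls those of our rectangles in $\Omega$ for which $\av{1_G}_R\ge1/64$. The others lie in $\{M1_{E\setminus G}\ge1/64\}$, a set of measure at most $|\Omega|/2$. Thus the Carleson constant $K$, which is finite, satisfies $K\le CL^8+K/2$.
\end{proof}

\begin{lemma}\label{maxl}
For every Haar sum $F$ and every set $Z$,
$$\big\|\max_R|\av{F}_R|\av{1_Z\sqrt\si}_R1_R\big\|_{L^2}\lessapprox\|1_ZF\|_\si+\|X_1F\|_\si+\|X_2F\|_\si+\|SF\|_\si.$$
\end{lemma}

\begin{proof}
Let $g=1_Z\sqrt\si$. Parseval's identity in each variable gives
$$\av{F}_R\av{g}_R=\frac1{|R|}\sum_{P\subset R}(-1)^{d(P)}\Delta_PF\,\Delta_Pg\,|P|,$$
where $d(P)$ is the number of non-minimal sides of $P$. So the function to be estimated is at most $M(\sum_P|\Delta_PF\Delta_Pg|1_P)$. The cells contribute $|Fg|$ to this sum. By (\ref{c2}) and Lemma \ref{carl}, the square of the $L^2$ norm of the rest is $\lessapprox\sum_{d(P)\ge1}(\Delta_PF)^2\si(P)$. This is at most $\|X_1F\|_\si^2+\|X_2F\|_\si^2+\|SF\|_\si^2$.
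\end{proof}

\subsection{The key lemma}
For a family $\mathcal R$ of proper rectangles, put
$$\ka_2(\mathcal R)=\max_I\ka\big(\{J:I\times J\in\mathcal R\},\av{\si}_I\big),$$
where $\av{\si}_I$ is a function of $y$. Define $\ka_1(\mathcal R)$ symmetrically. By Lemma \ref{one}, a Haar sum over $\mathcal R$ satisfies
\begin{equation}\label{xk}
\|X_iF\|_\si^2\lesssim\ka_i(\mathcal R)\|SF\|_\si^2.
\end{equation}

\begin{lemma}\label{classes}
{\rm(i)} The proper rectangles can be divided into $O(L^2)$ families, called $\si$-classes. Each class $\mathcal R$ has a parameter $a\in[1,A]$ such that $\av{\si}_R\approx a\av{\sqrt\si}_R^2$ on $\mathcal R$ and $\ka_1(\mathcal R)\ka_2(\mathcal R)\lesssim a$.

{\rm(ii)} If a $(\si,i,6L)$-light set $Z$ fills at least $1/16$ of each $R\in\mathcal R$, then $\ka_i(\mathcal R)\lesssim L$.
\end{lemma}

\begin{proof}
(i) Put $v_I(y)=\av{\sqrt{\si(\cdot,y)}}_I^2$. For $R=I\times J$ we have $\av{\si}_R\ge\av{v_I}_J\ge\av{\sqrt\si}_R^2$. Form a class by fixing powers of two $a_1,a_2\ge1$ with
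$$a_1\le\av{\si}_R/\av{v_I}_J<2a_1,\qquad a_2\le\av{v_I}_J/\av{\sqrt\si}_R^2<2a_2,$$
and let $a=a_1a_2$. Within a class, $J$ is $2a_2$-flat for $v_I$ and $\av{\si}_R\approx a_1\av{v_I}_J$. So $\ka_2\lesssim a_2$ by (\ref{flat}). By Minkowski's inequality, $\av{v_I}_J\le\av{\av{\si}_J^{1/2}}_I^2$. Thus $I$ is $2a_1$-flat for $\av{\si}_J$, and $\ka_1\lesssim a_1$.

(ii) Let $i=2$. Fix $Q=I\times J'\in\mathcal R$, and consider the rectangles $R=I\times J\subset Q$ in $\mathcal R$. By the weak type $(1,1)$ inequality, those with $\av{\si}_R\le A^8\av{\si}_Q$ contribute $\lesssim L\si(Q)$ to $\int\max\av{\si}_R1_R$.

For the others, let $D$ be the set of $(x,y)\in Z\cap Q$ with $\si(x,y)>A^6\av{\si(x,\cdot)}_{J'}$. Then $\si(D)\le A^{-4}\si(Q)$. Outside $1/32$ of $R$ we have both $\si\ge\av{\si}_R/(64A)$ and $\av{\si(x,\cdot)}_{J'}\le64\av{\si}_Q$. The points of $Z\cap R$ with these two properties lie in $D$. So $\av{\si}_R\lesssim A\av{1_D\sqrt\si}_R^2$, and these rectangles contribute $\lesssim A\si(D)\le\si(Q)$.
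\end{proof}

The proof of the next lemma treats nested and crossing pairs of rectangles separately. This device is common in multi-parameter embedding theorems; see, for example, \cite{PP}.

\begin{lemma}\label{key}
Let $\mathcal R$ be contained in a $\si$-class with parameter $a$, and let a set $Z$ fill at least $1/16$ of each $R\in\mathcal R$. Put $\Lambda=A$, $\sqrt{Aa}$ or $\sqrt A$, according as $Z$ is known to be $(\si,i,6L)$-light for none, one or both of the values $i=1,2$. Then
$$\|F\|_\si^2\lessapprox\Lambda\|SF\|_\si^2$$
for all Haar sums $F$ over $\mathcal R$. Consequently, for all $f$,
\begin{equation}\label{dual}
\sum_{R\in\mathcal R}\frac{(\Delta_Rf)^2}{\av{\si}_R}|R|\lessapprox\Lambda\|f\|_w^2.
\end{equation}
\end{lemma}

\begin{proof}
Assume that $\|SF\|_\si=1$, and put $\xi_i=\|X_iF\|_\si$. In one variable,
\begin{equation}\label{prod}
FG=\sum_I\big(\Delta_IF\av{G}_I+\av{F}_I\Delta_IG\big)r_I+\sum_I\Delta_IF\Delta_IG\,1_I
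\end{equation}
for Haar sums, with $I$ non-minimal. Using this in both variables, we obtain $\|F\|_\si^2\le\xi_1^2+\xi_2^2+2\Sigma_1+2\Sigma_2$, where
\begin{align*}
\Sigma_1&=\sum_{R\in\mathcal R}|\Delta_R\si|\,|\Delta_RF|\,|\av{F}_R|\,|R|,\\
\Sigma_2&=\sum_{P=I\times J\ \rm proper}|\Delta_P\si|\,|\av{\Delta_IF}_J|\,|\av{\Delta_JF}_I|\,|P|.
\end{align*}

For $\Sigma_1$, let $m_R$ be a median of $\si$ on $Z\cap R$. Then $m_R\lesssim\av{1_Z\sqrt\si}_R^2$. By the Cauchy-Schwarz inequality, (\ref{c1}), and Lemmas \ref{carl} and \ref{maxl},
$$\Sigma_1\le\Big(\sum_{R\in\mathcal R}\frac{(\Delta_R\si)^2}{\av{\si}_R}\av{F}_R^2|R|\Big)^{1/2}\lessapprox\sqrt A\,\big(\|1_ZF\|_\si+\xi_1+\xi_2+1\big).$$

For $\Sigma_2$, restrict $P$ to one $\si$-class $\mathcal P$, with parameter $p$. A median $m_P$ of $\si$ on $P$ satisfies $m_P\lesssim\av{\si}_P/p$. By Lemma \ref{carl} and (\ref{c3}), this part of $\Sigma_2$ is
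\begin{align*}
&\lessapprox\sqrt{A/p}\int\Big(\sum_{P\in\mathcal P}\av{\si}_P^2\av{\Delta_IF}_J^2\av{\Delta_JF}_I^21_P\Big)^{1/2}\\
&\le\sqrt{A/p}\int(Y_1Y_2)^{1/2}.
\end{align*}
Here
$$Y_2=\sum_I\max_{J:\,P=I\times J\in\mathcal P}\av{\si}_P\av{\Delta_IF}_J^21_P,$$
and $Y_1$ is defined symmetrically. For fixed $I$ and $\lambda>0$, apply the definition of $\ka_2(\mathcal P)$ to the maximal $J$ with $I\times J\in\mathcal P$ and $\av{\Delta_IF}_J^2>\lambda$. Integrating in $\lambda$ and summing over $I$, we get $\int Y_2\le\ka_2(\mathcal P)\xi_2^2$. Likewise $\int Y_1\le\ka_1(\mathcal P)\xi_1^2$. Since $\ka_1(\mathcal P)\ka_2(\mathcal P)\lesssim p$, it follows that $\Sigma_2\lessapprox\sqrt A\,\xi_1\xi_2$.

With (\ref{xk}), these estimates give
$$\|F\|_\si^2\lessapprox\sqrt{A\ka_1(\mathcal R)\ka_2(\mathcal R)}+\sqrt A\,\|1_ZF\|_\si.$$
As $\ka_1\ka_2\lesssim a\le A$, this implies $\|F\|_\si^2\lessapprox A$. If $Z$ is light in direction 2, say, then $\|1_ZF\|_\si^2\lessapprox\ka_1$ by Lemma \ref{onlight}, and so $\|F\|_\si^2\lessapprox\sqrt{A\ka_1\ka_2}\lesssim\sqrt{Aa}$. If $Z$ is light in both directions, then in addition $\ka_1\ka_2\lesssim L^2$. Finally, (\ref{dual}) follows by pairing $f$ with $F=\sum_{R\in\mathcal R}\av{\si}_R^{-1}\Delta_Rf\,r_R$.
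\end{proof}

\subsection{Shifted functions}
We call $F$ a \emph{shift} of $f$ if
$$F=\sum_{R\in\mathcal R}c_R\,\Delta_Rf\,r_{\tau R},\qquad|c_R|\le1,$$
where $\tau$ maps a family $\mathcal R$ of proper rectangles injectively to proper rectangles, one of $R,\tau R$ contains the other, and their areas differ by a factor of at most $4$.

\begin{lemma}\label{shifted}
Let $\|f\|_w\le1$. Every shift of $f$ is a sum of $O(L^4)$ Haar sums $F$, for each of which there are $\lambda_1,\lambda_2\in[1,A]$ such that for $i=1,2$,
$$\|X_iF\|_w^2\lessapprox\lambda_i\|SF\|_w^2,\qquad\|SF\|_w^2\lessapprox A^2\lambda_i^{-1/2},\qquad\|F\|_w^2\lessapprox A^{5/2}.$$
In particular, $\|SF\|_w\lessapprox A$ and $\|X_iF\|_w\lessapprox A^{5/4}$.
\end{lemma}

\begin{proof}
Intersecting the two partitions in Lemma \ref{dich} gives four sets. In each direction, each of them is designated light for exactly one of $\si$ and $w$. One of the four, $Z$, fills a quarter of the smaller of $R$ and $\tau R$, and hence $1/16$ of both. Split $\mathcal R$ according to $Z$, the $\si$-class of $R$ and the $w$-class of $\tau R$. Let $F$ be one of the resulting pieces, and let $a,a'$ be the parameters of the two classes.

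The rectangles $R$ and $\tau R$ are nested and comparable. So $\av{\si}_R\av{w}_{\tau R}\lesssim A$ and $\av{\sqrt\si}_R\av{\sqrt w}_{\tau R}\gtrsim1$, and therefore $aa'\lesssim A$. Let $\Lambda$ and $\Lambda'$ be the constants of Lemma \ref{key} for $\si$ and the rectangles $R$, and for $w$ and the rectangles $\tau R$. Then
$$\|SF\|_w^2\lessapprox A\Lambda,\qquad\|F\|_w^2\lessapprox A\Lambda\Lambda'.$$
The pair $(\Lambda,\Lambda')$ is $(\sqrt A,A)$, $(A,\sqrt A)$ or $(\sqrt{Aa},\sqrt{Aa'})$. In every case $\Lambda\Lambda'\lesssim A^{3/2}$.

If $Z$ is designated light for $w$ in direction $i$, take $\lambda_i=1$. Otherwise take $\lambda_i=a'$, and note that then $\Lambda\le\sqrt{Aa}\lesssim A/\sqrt{a'}$. In both cases the estimate for $X_iF$ follows from (\ref{xk}) and Lemma \ref{classes}.
\end{proof}

\subsection{Completion of the proof}
For a dyadic lattice on $\R$, let
$$Uf=\sum_I\Delta_If\,(r_{I_+}-r_{I_-}).$$
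We use two published facts. First, $H$ is a constant multiple of the average of $U$ over randomly translated and dilated lattices, in the weak sense on $L^2$ \cite{P1,Hy}. Second, for any product of two lattices, the sequence $|\Delta_Rb|^2$ has Carleson constant $\lesssim\|b\|_{BMO}^2$ \cite{PW,T}.

\begin{proof}[Proof of Theorem \ref{upper}]
We may assume that $b$ is bounded. Indeed, let $\phi_\delta$ be a smooth approximate identity on $\R$. The convolutions of $b$ with $(\phi_\delta-\phi_{1/\delta})^{\otimes2}$ are bounded, have $BMO$ norm $\lesssim\|b\|_{BMO}$, and converge to $b$ in the weak$^*$ sense. Let $\|b\|_{BMO}=1$, and choose a large integer $L$ with $[w]_{A_2}\le A=2^L\lesssim[w]_{A_2}$. By averaging, it suffices to prove
\begin{equation}\label{goal}
\Big|\int g\,[U_1,[U_2,b]]f\Big|\lessapprox A^{9/4}\quad\text{when}\quad\|f\|_w\le1,\ \|g\|_\si\le1.
\end{equation}

We may take all functions real. We may also take $f$ and $g$ to be finite Haar sums, since these are dense in $L^2(1+w)$ and $L^2(1+\si)$. For almost every pair of lattices, we can then choose $Q_0$ so large, and the cells so small, that all the rectangles involved are proper. On each cell replace $w$ by $\exp\av{\log w}$. By Jensen's inequality this increases no dyadic average of $w$ or $\si$. So we are in the setting of (\ref{a2}).

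In one variable, $\int g[U,b]f=\int b\,(fU^*g-gUf)$, where
$$U^*g=\frac12\sum_I(\Delta_{I_+}g-\Delta_{I_-}g)r_I.$$
Define $U^\sharp$ by the same formula with a plus sign. Expand both products by (\ref{prod}). The two diagonal sums combine into $-\sum_I\Delta_If\,\Delta_IU^\sharp g\;r_I$. Hence $fU^*g-gUf$ is a Haar sum. Its coefficient at $I$ is a signed sum of five terms of the form
$$\Delta_IF\av{G}_I,\qquad\av{F}_I\Delta_IG\qquad\text{or}\qquad\Delta_IF\Delta_IG,$$
with $F\in\{f,Uf\}$ and $G\in\{g,U^*g,U^\sharp g\}$.

Apply this in both variables. The functions that arise are sums of at most four shifts of $f$ or of $g$. Split them by Lemma \ref{shifted}, with $\si$ in place of $w$ for $g$. It remains to estimate sums
$$\Sigma=\sum_{R\ \rm proper}|\Delta_Rb|\,|F_R|\,|G_R|\,|R|.$$
Here $F$ and $G$ are pieces given by that lemma, $F_R$ and $G_R$ are obtained by taking a difference or an average in each variable, and in neither variable are both functions averaged. Up to symmetry there are three cases.

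\vskip 2mm
\emph{Case 1: $F_R=\Delta_RF$, and $G_R$ contains a difference.} Then $|G_R|\le2X_iG$ on $R$ for a fixed $i$. By (\ref{c3}),
$$\Sigma\lesssim\|SF\|_w\|X_iG\|_\si\lessapprox A\cdot A^{5/4}.$$

\emph{Case 2: $F_R=\Delta_RF$ and $G_R=\av{G}_R$.} By (\ref{jensen}), (\ref{c1}) and Lemma \ref{maxl} with $Z=Q_0$,
$$\Sigma\le\|SF\|_w\Big(\sum_R(\Delta_Rb)^2\av{G}_R^2\av{\sqrt\si}_R^2|R|\Big)^{1/2}\lessapprox A\cdot A^{5/4}.$$

\emph{Case 3: $F_R=\av{\Delta_IF}_J$ and $G_R=\av{\Delta_JG}_I$.} By (\ref{c3}),
$$\Sigma\lesssim\int X_2F\cdot X_1G.$$
Let $\lambda$ be the product of the number $\lambda_2$ for $F$ and the number $\lambda_1$ for $G$. Put $N=\|SF\|_w\|SG\|_\si$. Lemma \ref{shifted} gives
$$\Sigma\lessapprox\lambda^{1/2}N,\qquad N\lessapprox A^2\lambda^{-1/4}.$$
This is not enough when $\lambda$ is much larger than $A$, and here we use Theorem \ref{part}.

Let $Z_1^k\cup Z_2^k$, $0\le k\le L$, be the partitions of that theorem, and put $Z_1^{L+1}=Z_2^{-1}=Q_0$. By (\ref{rh}), these two extra sets are light with the parameters given by the same formulas. Considering the least $k$ with $z\in Z_1^k$, we see that the sets $Z_1^k\cap Z_2^{k-1}$, $0\le k\le L+1$, cover $Q_0$. Each of them is $(\si,1,n_1)$-light and $(w,2,n_2)$-light with $n_1n_2=2AL^6$. On each set, apply the Cauchy-Schwarz inequality and Lemma \ref{onlight}. This gives $\Sigma\lessapprox A^{1/2}N$. Taking the geometric mean of the two bounds for $\Sigma$, we conclude that
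$$\Sigma\lessapprox(A\lambda)^{1/4}N\lessapprox A^{9/4}.$$
This proves (\ref{goal}).
\end{proof}

\section{Proof of Theorem \ref{lower}}
Let $\Gamma$ be the lattice $\mathbb Z^2$ rotated through an angle with irrational tangent, and let $\X=\R^2/\Gamma$. The frequencies of $\X$ are the points of $\Gamma$, and only the origin lies on a coordinate axis. So $T=H_1H_2$ is defined on functions on $\X$ with mean zero.

In this section $M$ is the maximal operator over all rectangles with sides parallel to the axes, acting on periodic functions. We have $M\le M_1M_2$, where $M_i$ are the directional maximal operators. By transference, each $M_i$ is of weak type $(1,1)$ on $\X$ and has norm $\lesssim p'$ on $L^p(\X)$.

\subsection{The building block}
We exploit the failure of weak type $(1,1)$ for $T$. The proof uses the random translations of E. M. Stein \cite{S} and the iteration algorithm of J. L. Rubio de Francia.

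\begin{lemma}\label{block}
For every large integer $\ell$ there are real continuous functions $\ga,v,\phi$ on $\X$, with $\ga$ smooth, such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\int\ga=0$, $|\ga|\le v$, $\int v\lesssim1/\ell$ and $Mv\lesssim\ell^2(1+v)$;
\item $0\le\phi\lesssim1$, $\int\phi=1$ and $|\{\phi>0\}|\le1/2$;
\item on $\{\phi>0\}$ we have $v=0$, $Mv\lesssim1$ and $T\ga\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=1+1/\ell$. Fix a smooth $\eta\ge0$, supported in $[0,1]^2$, with integral $1$. On $\R^2$ we have $T\eta(x,y)\ge1/(\pi^2xy)$ for $x,y>2$. Let $\psi=e^\ell(\eta-\eta(\cdot-z_0))$. If $z_0$ is far enough away, then $|T\psi|>2$ on a bounded set of measure $\gtrsim\ell e^\ell$.

Let $\psi_\delta$ be the periodization of $\psi(\cdot/\delta)$. The Fourier series of $(T\psi_\delta)(\delta z)$ is a Riemann sum for $T\psi(z)$, and it converges to $T\psi(z)$ locally uniformly as $\delta\to0$. So, for small $\delta$,
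$$|\{|T\psi_\delta|>1\}|\gtrsim\delta^2\ell e^\ell,\qquad\|\psi_\delta\|_{L^p}^p\lesssim\delta^2e^\ell,\qquad|\operatorname{supp}\psi_\delta|\le2\delta^2.$$
Let $\ga$ be a sum of $\lceil(\delta^2\ell e^\ell)^{-1}\rceil$ independent random translates of $\psi_\delta$, with independent random signs. The expectation of $\|\ga\|_{L^p}^p$ is $\lesssim1/\ell$, and that of $|\{|T\ga|>1\}|$ is $\gtrsim1$. After a change of sign if necessary, some outcome satisfies
$$\|\ga\|_{L^p}\lesssim1/\ell,\qquad|\{T\ga>1\}|\gtrsim1,\qquad|\operatorname{supp}\ga|\lesssim e^{-\ell}.$$

Put $V=\sum_{k\ge0}(C\ell^2)^{-k}M^k|\ga|$ with $C$ large. Then $V$ is continuous, $MV\lesssim\ell^2V$ and $\|V\|_{L^p}\lesssim1/\ell$. Moreover,
$$|\{MV\ge K\}|\lesssim K^{-1}\|M_2V\|_{L^p}\lesssim K^{-1}.$$
For a large absolute $K$, the open set $\{T\ga>1,\ MV<K\}\setminus\operatorname{supp}\ga$ therefore has measure $\gtrsim1$. Choose $\phi$ satisfying (ii) and supported in this set. Let $v=\chi V$, where $0\le\chi\le1$ is continuous, vanishes on $\operatorname{supp}\phi$, and equals $1$ on $\operatorname{supp}\ga\cup\{MV\ge K\}$.
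\end{proof}

\subsection{Construction of the weight}
We repeat the block at $\ell^2$ widely separated frequencies, as in the transference argument of J. Bourgain \cite{B}.

\begin{prop}\label{double}
Let $n=\ell^2$. There is a positive continuous $\Gamma$-periodic weight $w$ with $[w]_{A_2}\lesssim n$ and $\|H_1H_2\|_{L^2(w)}\gtrsim n^{5/4}$.
\end{prop}

\begin{proof}
For $(\theta_1,\dots,\theta_n)\in\X^n$, put $\Phi_0=1$ and
$$\Phi_k=\phi(\theta_1)\cdots\phi(\theta_k),\qquad\Sigma_k=\Phi_0+\dots+\Phi_k,\qquad q_k=\Phi_k/\Sigma_k.$$
Define
$$W=\frac1{\Sigma_n}\Big(1+\sum_{k=1}^nq_{k-1}v(\theta_k)\Big),\qquad f=\Sigma_n,\qquad g=\sum_{k=1}^nq_{k-1}\ga(\theta_k).$$
Let $\tilde g$ be given by the last formula with $T\ga$ in place of $\ga$.

If $q_{k-1}v(\theta_k)\ne0$, then $k$ is the first index with $\phi(\theta_k)=0$, and $\Sigma_n=\Sigma_{k-1}$. So at each point the sums over $k$ in $W$ and $g$ have at most one non-zero term. It follows that
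\begin{equation}\label{norms}
\int f^2W=n+1+n\int v\lesssim n,\qquad\int g^2W^{-1}\le n\int|\ga|\lesssim\frac n\ell.
\end{equation}
By (ii), the integral of $\Sigma_k$ over $\{\Phi_k>0\}$ is at most $2$. Since $\int\Phi_k=1$, the Cauchy-Schwarz inequality gives $\int q_k\Phi_k\ge1/2$. Hence
\begin{equation}\label{pair}
\int f\tilde g=\sum_{k=1}^n(n-k+1)\int q_{k-1}\Phi_{k-1}\int\phi\,T\ga\gtrsim n^2.
\end{equation}

Let $\mathbb E_k$ denote integration in $\theta_{k+1},\dots,\theta_n$. Fix $\theta_1,\dots,\theta_{k-1}$. We claim that for every rectangle $R$ in the variable $\theta_k$,
\begin{equation}\label{cond}
\av{\mathbb E_kW}_R\av{\mathbb E_kW^{-1}}_R\lesssim n.
\end{equation}
If $\Phi_{k-1}=0$, then $W$ does not depend on the remaining variables. Otherwise put $q=q_{k-1}\le1$. From $q_i/\Sigma_i\le1/\Sigma_{i-1}-1/\Sigma_i$ and $W^{-1}\le\Sigma_n$ we get
$$\mathbb E_kW\lesssim\frac{1+qv(\theta_k)}{\Sigma_{k-1}},\qquad\mathbb E_kW^{-1}\le\Sigma_{k-1}\Big(\frac1{1+qv(\theta_k)}+n\phi(\theta_k)\Big).$$
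By (i), $M(1+qv)\lesssim n(1+qv)$. By (ii) and (iii), $\av{1+v}_R\av{\phi}_R\lesssim1$. This proves (\ref{cond}).

For a function $\Theta$ on $\X^n$ and a large integer $N$, write
$$\Theta^N(z)=\Theta(Nz,N^2z,\dots,N^nz).$$
We take $w=W^N$. Let $R$ be a rectangle with longer side $d$. Let $k$ be the least index in $\{1,\dots,n\}$ with $N^{k+1}d\ge N^{1/2}$, or $k=n$ if there is none. For continuous $\Theta$,
$$\av{\Theta^N}_R-\av{(\mathbb E_k\Theta)^N}_R\to0\qquad(N\to\infty)$$
uniformly in $R$. It is enough to check this for characters. If a character involves a variable $\theta_j$ with $j>k$, then both coordinates of its frequency on $\R^2$ are at least a fixed multiple of $N^{k+1}$ in size. So its average over $R$ is $O(N^{-1/2})$. Also, the first $k-1$ variables change by $O(N^{-1/2})$ on $R$. Hence (\ref{cond}) gives $[w]_{A_2}\lesssim n$ for all large $N$.

To estimate the norm, replace $f$, the $q_{k-1}$ and $\ga$ in the test functions by trigonometric polynomials, keeping $\int\ga=0$ and the bounds in (\ref{norms}) and (\ref{pair}). The weight is left unchanged. For large $N$, no frequency of $g^N$ lies on an axis, and the multiplier of $H_1H_2$ takes $g^N$ to $\tilde g^N$. Let $\zeta\ne0$ be a real Schwartz function whose Fourier transform has compact support. Test $H_1H_2$ on $\zeta(\delta\cdot)f^N$ and $\zeta(\delta\cdot)g^N$, and let $\delta\to0$. The normalized integrals tend to means over $\X$. For large $N$ these are close to the integrals in (\ref{norms}) and (\ref{pair}). Therefore
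$$\|H_1H_2\|_{L^2(w)}\gtrsim\frac{n^2}{n^{1/2}(n/\ell)^{1/2}}=n^{5/4}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $w$ be as in Proposition \ref{double}. The operator $H_1H_2$ is a signed sum of the four quadrant projections. So there are $\e\in\{-1,1\}^2$ and $f\ne0$, with $\widehat f\in C_c^\infty$, such that $\|P_{-\e}f\|_w\gtrsim n^{5/4}\|f\|_w$. Let $\rho=1-e^{-n}$ and
$$\beta(t)=\log(1-\rho e^{it}),\qquad u(t)=1+\frac1{n|1-\rho e^{it}|}.$$
On $[-\pi,\pi]$ we have $|1-\rho e^{it}|\approx|t|+e^{-n}$. Hence the mean of $u$ is $\approx1$, the $A_2$ constant of $u$ on $\R$ is $\lesssim n$, and the mean of $|\beta|^2u$ is $\gtrsim n^2$. For a new large parameter $N$, put
$$t=N(\e_1x+\e_2y),\qquad b=\beta(t),\qquad w'=w\,u(t).$$

All frequencies of $b$ lie in the quadrant $\e$. So $\int bh=2i\int(\operatorname{Im}b)P_{-\e}h$ for $h\in H^1$. Since $|\operatorname{Im}b|\le\pi/2$, we have $\|b\|_{BMO}\lesssim1$.

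Next, $[w']_{A_2}\lesssim n$ for large $N$. Indeed, suppose that the longer side of $R$ is at least $N^{-1/2}$. Then the averages of $w'$ and $1/w'$ over $R$ are at most constant multiples of those of $w$ and $1/w$, because $w$ is uniformly continuous and bounded below. On a smaller rectangle $w$ is almost constant, and the distribution of $t$ has density at most twice that of the uniform distribution on an interval.

Finally, for large $N$ the functions $bf$, $bH_1f$ and $bH_2f$ have spectrum in the quadrant $\e$. Therefore
$$C_bf=b\,(H_1+i\e_1)(H_2+i\e_2)f=-4\e_1\e_2\,b\,P_{-\e}f.$$
As $N\to\infty$, the functions $u(t)$ and $|b|^2u(t)$ converge weakly to their means. So, for large $N$,
$$\|C_bf\|_{w'}\gtrsim n\|P_{-\e}f\|_w\gtrsim n^{9/4}\|f\|_{w'}.$$
For large $A$, choose $n\approx A$ with $[w']_{A_2}\le A$ and normalize $b$. For bounded $A$, the constant weight suffices.
\end{proof}

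\end{document}
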